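\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{times,amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newcounter{prob}
\newcommand{\problem}[3]{\stepcounter{prob}\par\medskip\noindent
\textbf{Problem \arabic{prob}} (\textsc{#1}).\par\nopagebreak
\begin{tabular}{p{1.9cm}p{11.5cm}}
\textsc{Instance}: & #2\\ \textsc{Question}: & #3
\end{tabular}\par\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\lk}{\operatorname{lk}}

\begin{document}

\title{Undecidability of Embeddability in Codimension Two}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Whether a simplicial complex embeds in $\R^d$ is a basic question of computational topology. For complexes of dimension $d-2$ with $d\geq 4$ it is known to be NP-hard, but its decidability has remained open.

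We prove that it is undecidable. For $d\geq 5$ this holds both for piecewise linear and for topological embeddings. For $d=4$ it holds for topological embeddings: no algorithm decides whether a finite $2$-complex is homeomorphic to a subset of $\R^4$. In each dimension, the instances consist of one fixed complex with one variable disc attached. The reduction is from Hilbert's tenth problem, and it stores the unknowns in a family of tori resembling the implication gadget that Burton, Lewiner, Paix\~ao and Spreer designed for the erasability problem. The piecewise linear problem in $\R^4$ is not settled here.
\end{abstract}

\noindent
{\bf Keywords}: embeddability, simplicial complexes, undecidability, Hilbert's tenth problem, computational topology, linking numbers, capped gropes

\section{Introduction}

Planarity testing asks whether a $1$-dimensional complex fits in the plane. Matou\v{s}ek, Tancer and Wagner~\cite{MTW} began the systematic study of the corresponding question for $k$-dimensional complexes and piecewise linear (PL) embeddings in $\R^d$. It can be answered in polynomial time in the metastable range $2d\geq 3(k+1)$~\cite{CKV}. For $d=3$ it is decidable~\cite{MSTW}, and NP-hard if $k\geq2$~\cite{MRST}. For $d\geq4$ it is NP-hard whenever $(2d-2)/3\leq k\leq d$~\cite{MTW}.

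Much less is known about undecidability. In~\cite{MTW} it is proved for $d\geq 5$ and $k\in\{d-1,d\}$, using the unrecognizability of spheres. This argument needs complexes of codimension at most one. It gives nothing in $\R^4$, where the published unrecognizability results concern manifolds such as connected sums of copies of $S^2\times S^2$~\cite{Tancer,KLR}. Filakovsk\'y, Wagner and Zhechev~\cite{FWZ} announced undecidability for a large range of pairs with $d\geq8$. Their idea, which builds on~\cite{CKMVW}, is to treat linking numbers as the unknowns of a Diophantine system. However, Skopenkov~\cite{Sk} pointed out that the proof is incomplete. It needs certain linking numbers to be $\pm1$, whereas the available gadgets are only known to make them odd (see also~\cite{KS}). An embedding therefore yields a \emph{rational} solution, and the missing step is to make it integral.

In this article we supply such a step in codimension two. Our variable gadget resembles the implication gadget that Burton, Lewiner, Paix\~ao and Spreer~\cite{BLPS} used to prove that erasability of $2$-complexes is $W[P]$-complete. There, each premise of an implication is a punctured sphere with two tubes, and all the tubes end on one boundary circle of a surface representing the conclusion. The premises thus form a family of tori through a common circle, and the whole family fits in three dimensions. They study the free edges of this configuration, and we study its fundamental group. Each torus carries a curve that commutes with the common circle. We attach the circle to a commutator, which cannot be a proper power. Every such curve is then an integer power of the circle (Lemma~\ref{lem:integral}), and twisting the tori realizes all choices of exponents.

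Our first main result is that embeddability of $(d-2)$-complexes in $\R^d$ is undecidable for every $d\geq5$, in both the PL and the topological sense (Theorems~\ref{thm:sound} and~\ref{thm:high}). This includes $3$-complexes in $\R^5$, $4$-complexes in $\R^6$ and $5$-complexes in $\R^7$, which lie outside the range announced in~\cite{FWZ}.

Our second main result is that topological embeddability of $2$-complexes in $\R^4$ is undecidable (Theorems~\ref{thm:sound} and~\ref{thm:four}). Here general position no longer embeds the variable disc. We arrange for the space available to it to have nilpotent fundamental group, and apply Freedman's disc embedding theorem in a form due to Cha and Powell~\cite{CP}.

Several ideas are borrowed. Freedman, Krushkal and Teichner~\cite{FKT} first obstructed embeddings by combining van Kampen complexes, a disc attached along a commutator, and a theorem of Stallings. Quadratic equations are encoded by commutators as in~\cite{DLS}, and our lifting argument follows Dwyer~\cite{Dw}. That a nontrivial commutator in a free group is not a proper power is due to Sch\"utzenberger~\cite{Sch}; we need a pro-$p$ version. The use of an extra bottom surface in dimension four is modelled on Freedman's slicing of $\partial^2$-links~\cite{Fr}.

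\section{Preliminaries}\label{sec:prelims}

\paragraph*{Embeddings}
All complexes are finite, and $d\geq4$ is fixed. An \emph{embedding} is an injective continuous map, with no tameness assumed. A complex of dimension less than $d$ embeds in $\R^d$ if and only if it embeds in $S^d$, so we work in $S^d$.

\problem{Embeddability$_{k\to d}$}{A simplicial complex $K$ of dimension at most $k$.}{Is there an embedding $K\to\R^d$?}

\noindent
Asking for a PL embedding gives the problem \textsc{PL Embeddability}$_{k\to d}$.

\paragraph*{Bilinear equations}
There is an integer polynomial $P(N,z_1,\dots,z_s)$ for which no algorithm decides, given $N$, whether $P=0$ has an integer solution~\cite{Mat}. Naming all intermediate sums and products turns $P=0$ into a system of equations of degree at most two in unknowns $x_1,\dots,x_n$. We add a second set of unknowns $y_1,\dots,y_n$, put $x_0=y_0=1$, and add the equations $x_iy_0-x_0y_i=0$. The system can then be written as
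\[
E_N:\qquad Q_h(x,y)=\sum_{i,j=0}^n q_{hij}\,x_iy_j=0\qquad(h=1,\dots,m).
\]
Here $n$ and $m$ are fixed, and the integers $q_{hij}$ are computable from $N$. So the following problem is undecidable.

\problem{Bilinear Equations}{A positive integer $N$.}{Does $E_N$ have an integer solution with $x_0=y_0=1$?}

\paragraph*{Linking numbers}
For any embedding $f$ of a complex $L$ in $S^d$, Alexander duality gives $\tilde H_i(S^d\setminus fL)\cong \tilde H^{d-i-1}(L)$, naturally with respect to subcomplexes. In particular the complement is connected if $\dim L\leq d-2$. If $L$ is a $(d-2)$-sphere $S$, we obtain the linking number $\lk(\cdot,S)\colon\pi_1(S^d\setminus fS)\to\Z$.

The \emph{linking gadget} is the following $(d-2)$-complex on the vertices $0,\dots,d+2$. It contains all edges, all simplexes of dimension at most $d-2$ that avoid $0$, and all triangles through $0$ except $\{0,1,2\}$. Its \emph{circle} is $c=\partial\{0,1,2\}$ and its \emph{sphere} is $S=\partial\{3,\dots,d+2\}$. For $d=4$ this is the van Kampen complex used in~\cite{FKT}.

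\begin{theorem}[\cite{SS}; see also \cite{ST,KS}]\label{thm:link}
The linking gadget PL embeds in $\R^d$. Under every PL map to $\R^d$ in which disjoint simplexes have disjoint images, $c$ and $S$ have odd linking number.
\end{theorem}

By PL approximation, $\lk(c,S)$ is odd under every embedding.

\paragraph*{Commutators}
We write $[g,h]=ghg^{-1}h^{-1}$, and set $[g,{}_0\,h]=g$ and $[g,{}_{i+1}\,h]=[[g,{}_i\,h],h]$. We use the same notation for Lie brackets. The lower central series of a group $\Lambda$ is $\Lambda=\Lambda_1\supseteq\Lambda_2\supseteq\cdots$. The next fact is standard.

\begin{lemma}\label{lem:width}
If $\Lambda$ is nilpotent and generated by $a$ and $b$, then every element of $\Lambda_3$ has the form
\[
\kappa(w_1,w_2,w_3,w_4)=\big[[w_1,a][w_2,b],a\big]\,\big[[w_3,a][w_4,b],b\big],\qquad w_1,\dots,w_4\in\Lambda .
\]
\end{lemma}

\begin{proof}
It suffices to write each $z\in\Lambda_{j+1}$ as $[g,a][h,b]$ with $g,h\in\Lambda_j$. Suppose that this has been done modulo $\Lambda_l$, starting with $l=j+1$ and $g=h=1$. Modulo $\Lambda_{l+1}$ the error is central, and by bilinearity it equals $[g',a][h',b]$ for some $g',h'\in\Lambda_{l-1}$. Replace $g,h$ by $gg',hh'$ and continue.
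\end{proof}

\paragraph*{A model grope}
Take four once-punctured tori $F_1,\dots,F_4$, and on each a pair of simple closed curves $\sigma_i,\sigma_i'$ that cross once. Form a $3$-manifold $H$ from the products $F_i\times[-1,1]$ by gluing $\partial F_i\times[-1,1]$, for $i=2,3,4$, to annuli around $\sigma_1\times\{1\}$, $\sigma_2\times\{1\}$ and $\sigma_2'\times\{-1\}$, respectively. This is a thickened grope in the sense of~\cite[Chapter~2]{FQ}. On $\partial H$ lie the \emph{boundary curve} $\lambda=\partial F_1\times\{0\}$ and five \emph{tips}
\[
\tau_0=\sigma_3\times\{1\},\quad \tau_1=\sigma_3'\times\{-1\},\quad \tau_2=\sigma_4\times\{1\},\quad \tau_3=\sigma_4'\times\{-1\},\quad \tau_4=\sigma_1'\times\{-1\}.
\]
Each $F_i\times[-1,1]$ is a boundary sum of two solid tori with longitudes $\sigma_i\times\{1\}$ and $\sigma_i'\times\{-1\}$, and each gluing turns one of these solid tori into a collar. Hence $H$ is a ball with five $1$-handles, where $\tau_i$ runs once over the $i$-th handle and over no other.

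Fix such a handle structure. Let $R(t_0,\dots,t_4)$ be the word, possibly unreduced, that records how $\lambda$ runs over the handles. Since $\partial F_i$ represents $[\sigma_i,\sigma_i']$, in the free group we have
\begin{equation}\label{eq:R}
R=\big[\,[\,[t_0',t_1'],[t_2',t_3']\,],\,t_4'\,\big],
\end{equation}
where each $t_i'$ is a conjugate of $t_i^{\pm1}$.

\section{From bilinear equations to embeddability}\label{sec:reduction}

Most of our complex serves only to control the complement of an arbitrary embedding. We first list what is required of this part.

\begin{definition}[Frame]\label{def:frame}
Let $D=5m+20$. A \emph{frame} consists of a compact connected PL $d$-manifold $W\subset S^d$ and a PL embedded $(d-2)$-complex $K_0\subset S^d$. Their intersection is a graph $\Gamma\subset\partial W$, formed by two disjoint circles $a,b$ and an arc between them with midpoint $o$. We require the following.
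\begin{enumerate}
\item[(F1)] The group $\pi_1(W)$ is nilpotent.
\item[(F2)] There are subcomplexes $L_1\subseteq\dots\subseteq L_D$ of $K_0$, disjoint from $\Gamma$, such that all the maps $H_{d-3}(L_j;\Q)\to H_{d-3}(L_{j+1};\Q)$ are zero.
\item[(F3)] $L_1$ contains three disjoint linking gadgets, with circles $c_i$ and spheres $S_i^a$. Each $c_i$ is null-homotopic in $K_0$ minus the other two spheres. In $K_0$ minus all three spheres, $a$ is freely homotopic to $[c_1,c_2]c_3$, for suitable base paths. The same holds for $b$, with three further gadgets whose spheres are $S_i^b$.
\item[(F4)] The circle $a$ is null-homotopic in $K_0\setminus S_3^b$, and $b$ is null-homotopic in $K_0\setminus S_3^a$.
\end{enumerate}
\end{definition}

The gadgets may be subdivided, and those for $a$ may meet those for $b$.

\begin{lemma}\label{lem:frame}
A frame exists.
\end{lemma}

The proof is in Appendix~\ref{app:frame}. We fix one frame. It does not depend on $N$, so it is a constant of the reduction.

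\begin{definition}[Gadgets for the reduction]\label{def:gadgets}
The \emph{variable gadget} at $a$ consists of $n$ tori $S^1\times S^1$, each glued to $K_0$ by identifying $S^1\times\{*\}$ with $a$, and $(*,*)$ with the endpoint of the arc of $\Gamma$. We write $a_i$ for the circle $\{*\}\times S^1$ of the $i$-th torus, and put $a_0=a$. The variable gadget at $b$ and the circles $b_0,\dots,b_n$ are defined in the same way. All these circles are based at $o$ along the arc.

Let $K$ be the union of $K_0$, the two variable gadgets, and $4m$ new loops $w_{h1},\dots,w_{h4}$ at $o$, for $h=1,\dots,m$. Define edge loops in $K$ by
\begin{align*}
v_h&=\Big(\prod_{i,j=0}^n[a_i,b_j]^{q_{hij}}\Big)\,\kappa(w_{h1},\dots,w_{h4}), &
r&=\prod_{h=1}^m\big[[v_h,{}_h\,a],{}_{m-h}\,b\big],\\
r_i&=[r,{}_i\,a]\quad(i=0,\dots,4), &
\gamma_N&=R(r_0,\dots,r_4),
\end{align*}
with the products taken in a fixed order. The complex $K_N$ is $K$ with one disc attached along $\gamma_N$.
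\end{definition}

The complex $K_N$ has dimension $d-2$, and a triangulation of it can be computed from $N$. The purpose of the variable gadgets is expressed by the following lemma, proved in Appendix~\ref{app:integral}.

\begin{lemma}\label{lem:integral}
Under every embedding of $K$ in $S^d$, the number $\lk(a,S_3^a)$ is odd and divides $\lk(a_i,S_3^a)$ for all $i$. The same holds for $b$.
\end{lemma}

So although we cannot force a linking number to be $\pm1$, we can use it as a unit of measurement. This gives one direction of the reduction.

\begin{theorem}\label{thm:sound}
If $K_N$ embeds in $S^d$, then $N$ is a yes-instance of \textsc{Bilinear Equations}.
\end{theorem}

Condition (F2) lets us extend two linking numbers to a truncated Magnus expansion. The lowest term of $v_h$ in this expansion is a multiple of $Q_h$, and the disc forces all these terms to vanish. The details are in Appendix~\ref{app:sound}.

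\section{Embedding the complex}\label{sec:embedding}

In this section we assume that $(x,y)$ is an integer solution of $E_N$, and we extend the inclusion of $K_0$ to $K_N$.

\subsection{Placing the gadgets}

\begin{lemma}\label{lem:place}
The inclusion of $K_0$ extends to a PL embedding of $K$ in which the variable gadgets and the loops $w_{hl}$ lie in $\partial W$, and $r_0,\dots,r_4$ are null-homotopic in $W$.
\end{lemma}

\begin{proof}
Choose a thin solid torus $a\times D^2\subset\partial W$ that meets the arc of $\Gamma$ in a radius. In $D^2$ draw a bouquet of $n$ circles based at the centre and otherwise avoiding that radius. The product of $a$ with this bouquet is a copy of the variable gadget. Parametrize its $i$-th torus with $x_i$ Dehn twists along a curve parallel to $a$, so that $a$ is fixed and $a_i$ winds $x_i$ times around the solid torus. Then $a_i=a^{x_i}$ in $\pi_1(W)$. In the same way we arrange $b_j=b^{y_j}$.

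The subgroup $\Lambda=\langle a,b\rangle$ of $\pi_1(W)$ is nilpotent by (F1). Modulo $\Lambda_3$ we have
\[
\prod_{i,j}[a_i,b_j]^{q_{hij}}\equiv[a,b]^{Q_h(x,y)}=1 .
\]
By Lemma~\ref{lem:width} there are values in $\Lambda$ for the $w_{hl}$ that make every $v_h$ trivial. Represent them by loops in $\partial W$ that follow the arc and run parallel to $a$ and $b$ outside the two solid tori. Since $\dim\partial W\geq3$, we can make these loops embedded and disjoint from everything else, except at $o$. As all $v_h$ are trivial in $\pi_1(W)$, so are $r$ and the $r_i$.
\end{proof}

The interior of $W$ is still unused, and only the disc remains to be placed.

\subsection{Dimension at least five}

\begin{theorem}\label{thm:high}
If $d\geq5$ and $N$ is a yes-instance of \textsc{Bilinear Equations}, then $K_N$ PL embeds in $S^d$.
\end{theorem}

\begin{proof}
Embed $K$ as in Lemma~\ref{lem:place}. The loop $\gamma_N$ is null-homotopic in $W$, so it extends to a PL map of the disc. Using a collar, send the open disc into the interior of $W$. Since $2+2<d$, general position relative to the boundary makes this map injective on the open disc.
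\end{proof}

\subsection{Dimension four}

A \emph{capped grope of height two} consists of a once-punctured torus, called its first stage, two more attached along dual curves of the first, and four discs, called caps, attached along dual curves of those two. It is \emph{properly immersed} in a $4$-manifold $M$ if its boundary lies in $\partial M$, it is framed like the standard thickening of~\cite[Chapter~2]{FQ}, and its only singularities are transverse double points among the caps. Finitely generated nilpotent groups are \emph{good} in the sense of Freedman~\cite{FQ}. We use the following case of the disc embedding theorem.

\begin{theorem}[{\cite[Theorem~3.4]{CP}}]\label{thm:CP}
Let $\mathcal G$ be a properly immersed capped grope of height two in a smooth $4$-manifold $M$, with first stage $\mathcal G_1$ and regular neighbourhood $\nu\mathcal G$. Suppose that the image of
\[
\pi_1(\nu\mathcal G\setminus\mathcal G_1)\longrightarrow\pi_1(M\setminus\mathcal G_1)
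\]
is good. Then $M$ contains a flat, topologically embedded disc with the same framed boundary as $\mathcal G$.
\end{theorem}

The hypothesis concerns the complement of a surface, so (F1) does not imply it directly. The fifth tip of our model grope is there to make the meridian of that surface null-homotopic.

\begin{theorem}\label{thm:four}
If $d=4$ and $N$ is a yes-instance of \textsc{Bilinear Equations}, then $K_N$ embeds in $S^4$.
\end{theorem}

The proof is in Appendix~\ref{app:four}.

\section{Undecidability}

Theorems~\ref{thm:sound}, \ref{thm:high} and~\ref{thm:four} show that $N\mapsto K_N$ is a reduction from \textsc{Bilinear Equations}.

\begin{corollary}
\textsc{Embeddability}$_{k\to d}$ is undecidable for all $d\geq4$ and $k\geq d-2$. \textsc{PL Embeddability}$_{k\to d}$ is undecidable for all $d\geq5$ and $k\geq d-2$. Both statements hold for inputs consisting of a fixed complex with one disc attached.
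\end{corollary}

The disc given by Theorem~\ref{thm:CP} need not be PL, and we do not know whether it can be made so in our setting. For the PL problem in $\R^4$ we therefore obtain only the following alternative.

\begin{corollary}
Either \textsc{PL Embeddability}$_{2\to4}$ is undecidable, or some $2$-complex embeds in $\R^4$ topologically but not piecewise linearly.
\end{corollary}

The proof of Lemma~\ref{lem:integral} depends on the fundamental group of the complement, so our method says nothing about codimension three or more.

\appendix
\bigskip\noindent{\Huge\bf Appendix}

\section{Proof of Lemma~\ref{lem:frame}}\label{app:frame}

We first show how to remove one cohomology class while keeping the fundamental group nilpotent.

\begin{lemma}\label{lem:drill}
Let $V\subset S^d$ be a compact connected smooth $d$-manifold with nilpotent fundamental group, let $\Gamma_0\subset\partial V$ be a graph, and let $\eta\in H^2(V;\Z)$. Then there is a compact connected $d$-manifold $V'\subset V$ with nilpotent fundamental group such that $\Gamma_0\subset\partial V'$ and $\eta|_{V'}=0$.
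\end{lemma}

\begin{proof}
The class $\eta$ is dual to a properly embedded oriented submanifold $Y$ of codimension two, namely the zero set of a generic section of the corresponding complex line bundle. By general position $Y$ misses $\Gamma_0$. After adding a small sphere and joining components by tubes, we may assume that $Y$ is nonempty and connected. The map $\pi_1(V\setminus Y)\to\pi_1(V)$ is then onto, and its kernel is normally generated by one meridian $\mu$.

Add to $Y$ a tube $S^{d-3}\times[0,1]$, compatible with the orientation, that follows a loop $g$. This does not change the homology class of $Y$. By van Kampen's theorem, its only effect on the group of the complement is to identify the meridians at its two ends, which adds the relation $[\mu,g]=1$ (compare~\cite{Boyle}). Do this for each member of a finite generating set. The group of the complement becomes a central extension of $\pi_1(V)$, and so it is nilpotent. Let $V'$ be the complement of a thin open tubular neighbourhood of the resulting submanifold.
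\end{proof}

\paragraph*{The manifolds}
In $S^d\subset\R^{d+1}$ take the great spheres $\{z_1=z_2=0\}$ and $\{z_3=z_4=0\}$, with thin tubular neighbourhoods $U^a$ and $U^b$. Each neighbourhood is a copy of $S^{d-2}\times D^2$. The closed complement $W_1$ of their union is $T^2\times D^{d-2}$. Choose a disc $\{*\}\times D^2$ of $U^a$ that misses $U^b$, and a disc of $U^b$ that misses $U^a$. Their boundary circles, joined by an arc in $\partial W_1$, form a graph $\Gamma_0$.

Given $W_j$, apply Lemma~\ref{lem:drill} successively to the restrictions of a finite set of generators of $H^2(W_j;\Z)$, and call the result $W_{j+1}$. We obtain $W_1\supseteq\dots\supseteq W_D$, all with nilpotent fundamental group and with $\Gamma_0$ in their boundary. The maps $H^2(W_j;\Q)\to H^2(W_{j+1};\Q)$ are zero. Let $C_j$ be the closure of $S^d\setminus W_j$. By Alexander duality, the maps $H_{d-3}(C_j;\Q)\to H_{d-3}(C_{j+1};\Q)$ are zero as well. Triangulate $S^d$ so that all these sets are subcomplexes.

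\paragraph*{The linking gadgets}
In another copy of $S^d$, PL embed three linking gadgets in disjoint balls. Choose an embedded circle $\ell$, disjoint from the gadgets, that represents $[c_1,c_2]c_3$ in the complement of their spheres. Circles in $S^d$ are unknotted. So removing a thin open neighbourhood of $\ell$ leaves $S^{d-2}\times D^2$, with $\{*\}\times\partial D^2$ parallel to $\ell$. Identify this manifold with $U^a$.

Removing a circle from a manifold of dimension at least four does not change its fundamental group. Hence the homotopies required in (F3) exist in $U^a$, with the corresponding circle of $\Gamma_0$ in place of $a$. Do the same in $U^b$. The two discs chosen above provide the homotopies required in (F4), inside $U^a\cup U^b$.

\paragraph*{The complex}
Subdivide so that the gadgets are subcomplexes, and then subdivide barycentrically. Let $L_j$ be the $(d-2)$-skeleton of $C_j$. Since $H_{d-3}(L_j)=H_{d-3}(C_j)$, the maps in (F2) are zero. Take a collar $\partial W_D\times[0,1]$ in $W_D$, and put
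\[
K_0=L_D\cup(\Gamma_0\times[0,1]),\qquad \Gamma=\Gamma_0\times\{1\},\qquad W=W_D\setminus(\partial W_D\times[0,1)).
\]
Conditions (F1) and (F2) now hold.

Finally, let $P$ be any union of the six spheres. It is a full subcomplex of $C_D$. So $C_D\setminus P$ deformation retracts to the subcomplex spanned by the vertices outside $P$, and $L_D\setminus P$ deformation retracts to the $(d-2)$-skeleton of that subcomplex. As $d-2\geq2$, the inclusion $L_D\setminus P\to C_D\setminus P$ is an isomorphism on fundamental groups. The homotopies found above can therefore be taken in $K_0$, which proves (F3) and (F4).\qed

\section{Proof of Lemma~\ref{lem:integral}}\label{app:integral}

For a prime $p$ and a group $\pi$, let $\hat\pi$ be the inverse limit of the quotients of $\pi$ by its mod $p$ lower central series. This construction is functorial, and it takes $\Z$ to the $p$-adic integers $\Z_p$. We use two published facts.
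\begin{itemize}
\item A homomorphism that is bijective on $H_1(\cdot\,;\Z/p)$ and surjective on $H_2(\cdot\,;\Z/p)$ induces an isomorphism of all these quotients~\cite{St}.
\item Closed subgroups of free pro-$p$ groups are free pro-$p$~\cite{RZ}. In particular, two commuting elements are $p$-adic powers of a common element.
\end{itemize}
The complement of $s$ disjoint embedded $(d-2)$-spheres in $S^d$ has $H_1=\Z^s$ and $H_2=0$. The second homology of a space surjects onto that of its fundamental group $\pi$. So by the first fact, $\hat\pi$ is free pro-$p$ of rank $s$.

\begin{lemma}\label{lem:power}
If $g$ and $h$ are non-commuting elements of a free pro-$p$ group, then $[g,h]$ is not a $p$-th power.
\end{lemma}

\begin{proof}
Suppose that $[g,h]=u^p$, and let $G$ be the closed subgroup generated by $g,h,u$. It is free pro-$p$, so its abelianization is torsion-free. Hence $u$ lies in the closed commutator subgroup of $G$. It follows that $g$ and $h$ generate $G$. Since $G$ is not abelian, they form a basis. Send them to the standard generators of the group of upper unitriangular $3\times3$ matrices over $\Z/p$. The commutator subgroup of that group has order $p$, so $u^p$ maps to the identity. But $[g,h]$ does not.
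\end{proof}

Now fix an embedding of $K$, identify $K$ with its image, and write $S_i=S_i^a$. By Theorem~\ref{thm:link} and (F3), the number $\lk(c_i,S_j)$ is odd if $i=j$ and zero otherwise. Also $\lk(a,S_3)=\lk(c_3,S_3)$, which is odd.

Let $p$ be any prime, and put
\[
\pi=\pi_1\big(S^d\setminus(S_1\cup S_2\cup S_3)\big),\qquad \pi'=\pi_1\big(S^d\setminus(S_1\cup S_2)\big).
\]
In $\pi'$ we have $c_3=1$, so $a$ is conjugate to $[c_1,c_2]$. The linking numbers with $S_1$ and $S_2$ send $c_1$ and $c_2$ to linearly independent vectors of $\Z_p^2$. So these two elements do not commute in $\hat\pi'$. By Lemma~\ref{lem:power}, $a$ is not a $p$-th power in $\hat\pi'$, and therefore it is not one in $\hat\pi$.

The $i$-th torus of the variable gadget shows that $a$ and $a_i$ commute in $\pi$. Hence $a=u^s$ and $a_i=u^t$ for some $u\in\hat\pi$ and $s,t\in\Z_p$. We have just seen that $p$ does not divide $s$. Applying $\lk(\cdot,S_3)\colon\hat\pi\to\Z_p$ gives
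\[
\frac{\lk(a_i,S_3)}{\lk(a,S_3)}=\frac ts\in\Z_p .
\]
A rational number that lies in $\Z_p$ for every $p$ is an integer. The argument for $b$ is identical.\qed

\section{Proof of Theorem~\ref{thm:sound}}\label{app:sound}

Identify $K_N$ with its image in $S^d$, and put $V_j=S^d\setminus L_j$. These sets are open and connected. By (F2) and Alexander duality, the restrictions $H^2(V_j;\Q)\to H^2(V_{j+1};\Q)$ are zero. The set $V_D$ contains $\Gamma$, the variable gadgets, the loops $w_{hl}$ and the disc.

Define homomorphisms $\alpha,\beta\colon\pi_1(V_1)\to\Q$ by
\[
\alpha(g)=\frac{\lk(g,S_3^a)}{\lk(a,S_3^a)},\qquad \beta(g)=\frac{\lk(g,S_3^b)}{\lk(b,S_3^b)} .
\]
By (F4) we have $\alpha(b)=\beta(a)=0$. By Lemma~\ref{lem:integral}, the numbers $x_i=\alpha(a_i)$ and $y_j=\beta(b_j)$ are integers, and $x_0=y_0=1$. We show that they solve $E_N$.

\paragraph*{The expansion}
Let $I$ be the ideal generated by $A$ and $B$ in the free associative algebra $\Q\langle A,B\rangle$. Let $M_j$ be the multiplicative group $1+I/I^{j+1}$. Start with the homomorphism
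\[
\varphi_1\colon\pi_1(V_1)\to M_1,\qquad g\mapsto1+\alpha(g)A+\beta(g)B .
\]
Suppose that $\varphi_j\colon\pi_1(V_j)\to M_j$ has been defined, with $j<D$. The extension $M_{j+1}\to M_j$ is central, and its kernel is a finite-dimensional rational vector space $J$. The obstruction to lifting $\varphi_j$ lies in $H^2(\pi_1(V_j);J)$. Its pullback to $\pi_1(V_{j+1})$ has zero image in $H^2(V_{j+1};J)$, because that image is restricted from $V_j$. Since $H^2(\pi_1(V_{j+1});J)$ injects into $H^2(V_{j+1};J)$, the pullback itself is zero. So the composite $\pi_1(V_{j+1})\to M_j$ lifts to a homomorphism $\varphi_{j+1}$ into $M_{j+1}$. Let $\varphi=\varphi_D$.

\paragraph*{Lowest terms}
Say that $g$ \emph{begins with $\xi$ in degree $s$} if $\xi$ is homogeneous of degree $s$, possibly zero, and $\varphi(g)\equiv1+\xi$ modulo $I^{s+1}$. Such terms are unchanged by conjugation, and terms of equal degree add under multiplication. If $g$ and $g'$ begin with $\xi$ and $\xi'$ in degrees $s$ and $s'$, where $s+s'\leq D$, then $[g,g']$ begins with $[\xi,\xi']$ in degree $s+s'$.

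In degree one, $a$ begins with $A$ and $b$ with $B$. The relation $[a,a_i]=1$ gives $\beta(a_i)[A,B]=0$, so $a_i$ begins with $x_iA$. Likewise $b_j$ begins with $y_jB$. Whatever the loops $w_{hl}$ are, the factor $\kappa$ has no terms of degree one or two. Hence $v_h$ begins with $Q_h(x,y)[A,B]$ in degree two, and $r$ begins in degree $m+2$ with
\[
\xi=\sum_{h=1}^m Q_h(x,y)\,\big[[[A,B],{}_h\,A],{}_{m-h}\,B\big].
\]
Put $\xi_i=[\xi,{}_i\,A]$. By~\eqref{eq:R}, the loop $\gamma_N$ begins in degree $5(m+2)+10=D$ with
\[
\zeta=\pm\big[\,[\,[\xi_0,\xi_1],[\xi_2,\xi_3]\,],\,\xi_4\,\big].
\]
Since $\gamma_N$ bounds a disc in $V_D$, we have $\zeta=0$.

\paragraph*{Conclusion}
All these brackets lie in the free Lie algebra on $A$ and $B$. Any two linearly independent elements of a free Lie algebra freely generate a subalgebra, by the Shirshov--Witt theorem~\cite{Reu}. In particular, the $m$ brackets in the formula for $\xi$ are nonzero. They have different degrees in $A$, so they are linearly independent.

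Suppose that some $Q_h(x,y)$ is nonzero. Then $\xi\neq0$, so $A$ and $\xi$ are free generators of a subalgebra. By Lazard elimination~\cite{Reu}, so are $\xi_0,\dots,\xi_4$. This gives $\zeta\neq0$, a contradiction.\qed

\section{Proof of Theorem~\ref{thm:four}}\label{app:four}

Embed $K$ as in Lemma~\ref{lem:place}. Let $\Gamma^+\subset\partial W$ be the graph formed by $\Gamma$ and the loops $a_i$, $b_j$ and $w_{hl}$. Smooth $W$, and take a collar $\partial W\times[0,3]$ with $\partial W$ at level $0$. Write $W_{\geq t}=W\setminus(\partial W\times[0,t))$.

\paragraph*{Placing the grope}
A regular neighbourhood $X$ of $\Gamma^+$ in $\partial W$ consists of a ball for each vertex and a tube for each edge. Embed the handlebody $H$ of Section~\ref{sec:prelims} in $X$ as follows. Put its ball inside the ball at $o$, and let its $i$-th handle follow the edge loop $r_i$, running straight through the tubes. Then $\lambda$ passes through the tubes in exactly the order prescribed by $\gamma_N$.

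The tip $\tau_i$ is freely homotopic to $r_i^{\pm1}$. By Lemma~\ref{lem:place}, the curve $\tau_i\times\{3\}$ therefore bounds an immersed disc $\Delta_i$ in $W_{\geq3}$. We take these five discs in general position. A full twist in the $i$-th handle of $H$, made inside a vertex ball, changes by $\pm1$ the framing that $\partial H$ induces on $\tau_i$. It changes neither the other framings, nor the isotopy class of the link of tips, nor the order in which $\lambda$ passes through the tubes. So we may assume that the framing of each $\tau_i$ extends over $\Delta_i$.

\paragraph*{The boundary of the disc}
Let $\rho_t\colon X\to X$ shrink $X$ onto $\Gamma^+$. More precisely, $\rho_1$ is the identity, $\rho_t$ is an embedding for $t>0$, and $\rho_0$ collapses each ball to its vertex and each tube onto its edge. The map
\[
\lambda\times[0,1]\to\partial W\times[0,1],\qquad (z,t)\mapsto(\rho_t(z),t)
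\]
is injective and misses $K$ for $t>0$. At $t=0$ it traverses $\gamma_N$, pausing at the vertices. The pauses do not affect the homeomorphism type of the resulting complex, since collapsing finitely many disjoint boundary arcs of a disc gives a disc. It now suffices to find an embedded disc in $W_{\geq1}$ with boundary $\lambda\times\{1\}$.

\paragraph*{The capped grope}
Consider the product $H\times[2,3]$. From now on, $F_i$ denotes the middle copy $F_i\times\{0\}\times\{5/2\}$. The punctured torus $F=(\lambda\times[1,5/2])\cup F_1$ is properly embedded in $W_{\geq1}$. Choose a tubular neighbourhood of $F$ whose part over $F_1$ is $F_1\times[-1,1]\times[2,3]$. Let $M$ be its closed complement in $W_{\geq1}$.

Let $H'\subset H$ be the union of the pieces for $F_2$, $F_3$ and $F_4$. Then $H'\times[2,3]$, with the caps $\Delta_0,\dots,\Delta_3$, gives a properly immersed capped grope $\mathcal G$ of height two in $M$. Its body is the standard thickening, and its caps are correctly framed by the choice above. Its first stage is $F_2$, and it is attached to $\partial M$ along $\sigma_1\times\{1\}\times\{5/2\}$. Note that $W_{\geq3}\subset M\setminus F_2$.

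\paragraph*{The fundamental group}
We first show that a meridian of $F_2$ is null-homotopic in $M\setminus F_2$. The torus
\[
T=\sigma_1'\times\partial\big([-1,1]\times[2,3]\big)\subset\partial M
\]
crosses $\partial F_2$ exactly once. It contains the curve $\tau_4\times\{3\}$, which avoids the crossing point. A small circle in $T$ around that point is a meridian of $F_2$, and in the punctured torus it is the commutator of $\tau_4\times\{3\}$ with a dual curve. Since $\tau_4\times\{3\}$ bounds $\Delta_4$ in $M\setminus F_2$, the meridian is null-homotopic.

The map $\pi_1(\nu\mathcal G\setminus F_2)\to\pi_1(\nu\mathcal G)$ is onto, and its kernel is normally generated by this meridian. Hence the homomorphism
\[
\psi\colon\pi_1(\nu\mathcal G\setminus F_2)\to\pi_1(M\setminus F_2)
\]
factors through $\pi_1(\nu\mathcal G)$. Moreover, $\nu\mathcal G$ deformation retracts to the subspace $(H'\times\{3\})\cup\Delta_0\cup\dots\cup\Delta_3$, which lies in $W_{\geq3}$. So the image of $\psi$ is contained in the image of $\pi_1(W_{\geq3})\cong\pi_1(W)$. By (F1) it is finitely generated and nilpotent, and therefore good.

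\paragraph*{The disc}
Theorem~\ref{thm:CP} now gives a flat embedded disc in $M$ with the framed boundary of $\mathcal G$. Extended by the annulus $\sigma_1\times[0,1]\times\{5/2\}$, it is a framed compressing disc for $F$ along $\sigma_1$. Replace an annulus around $\sigma_1$ in $F$ by two parallel copies of this disc. The result is an embedded disc in $W_{\geq1}$ with boundary $\lambda\times\{1\}$, which completes the embedding of $K_N$.\qed

\end{document}
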